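\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Def}{Definition}[section]
{\theoremstyle{remark}\newtheorem{rem}{Remark}[section]}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\bf Particle-hole form factors and the X-ray edge singularity\\ of the Fermi gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
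\maketitle

\begin{abstract}
We consider the ideal Fermi gas in $\R^d$, $d\ge1$, when a bounded compactly supported potential is suddenly switched on. No symmetry, sign or smallness is assumed. We only exclude the isolated Fermi energies at which the scattering matrix has the eigenvalue $-1$. We prove that, in the thermodynamic limit, the photoemission and absorption spectra have an analytic density just above their threshold, and we determine its singularity in terms of the phase shifts at the Fermi level and of finitely many forced excitations. For a potential of one sign we obtain the power laws predicted by Mahan and by Nozi\`eres and De Dominicis, for all couplings up to the first one at which a phase shift reaches $\pm\pi/2$. For other potentials they hold in this range apart from isolated couplings. The proof separates the particle-hole form factors into a Cauchy part and a smooth part.
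\end{abstract}

\section{Introduction}

This article carries over to the X-ray edge problem a method devised for the massless XXZ chain. Kitanine, Kozlowski, Maillet, Slavnov and Terras showed in \cite{KKMST} that a particle-hole form factor of this chain is a product of two factors. One is smooth in the rapidities. The other comes from a Cauchy determinant and is singular at the Fermi boundary, where the shift function fixes a power of the system size. The states accumulating at that boundary fall into classes, and a change of class adds an integer to the shift function. Sums over these states were then studied in \cite{KKMST2,KKMST3}. We show that this structure does not require integrability, provided the shift function is allowed to be an operator, and that it controls the whole sum over the excited states near a threshold.

When a photon ejects a core electron in a metal, the conduction electrons suddenly feel the potential $V$ of the core hole. If their mutual interaction is neglected, they evolve with the Hamiltonian
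\begin{equation}\label{Ham}
 \mathbb H=\sum_k\big(-\Delta_k+V(\mathbf x_k)-\mu\big),
\end{equation}
where $\mu>0$ is the Fermi energy. The initial state $\psi_{\rm in}$ is the Fermi sea of $-\Delta$ in photoemission, and the Fermi sea with one added electron in absorption. In a finite box the measured spectrum is a sum of squared form factors over the eigenstates of \eqref{Ham},
\begin{equation}\label{sum}
 \sigma_L(I)=\sum_{\psi':\;E(\psi')-E_L\in I}|\langle\psi'|\psi_{\rm in}\rangle|^2 ,
\end{equation}
$E_L$ being the energy of the unperturbed sea. Following Mahan \cite{Mah} and Anderson \cite{And}, Nozi\`eres and De Dominicis \cite{ND} predicted that in infinite volume the density $\rho$ of this measure behaves above its threshold $E_0$ as
\begin{equation}\label{MND}
 \rho(E_0+s)\sim c\,s^{\theta-1}\ \ \text{(photoemission)},\qquad
 \rho(E_0+s)\sim c\,s^{\theta-2\delta/\pi}\ \ \text{(absorption)},\qquad
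 \theta=\sum_j\frac{\delta_j^2}{\pi^2}.
\end{equation}
Here $\delta_j$ are the phase shifts at the Fermi level, counted with multiplicity, and $\delta$ is that of the channel which receives the electron. See also \cite{DS} for the photoemission line.

The derivation in \cite{ND} treats a separable potential with a long-time approximation of the propagator. Contact potentials were later analyzed through Cauchy determinants, see the review \cite{OT}. The integer shifts of $\delta_j/\pi$ caused by bound states go back to \cite{Hop,CN}. For potentials without symmetry the exponent was obtained at the physical level of rigor in \cite{YY,AM}, the second of which uses a matrix Riemann--Hilbert problem. Recent studies of impurities in cold gases include \cite{Diz,Ors}.

The mathematical work known to us concerns a different, static quantity, the overlap of the two ground states in a box. Upper bounds were proved in \cite{KOS,GKM,GKMO,FP}; those of \cite{GKMO,FP} involve the exponent $\theta$. The exact exponent was found in \cite{Geb} for a point interaction. On the side of operator theory, the essential spectrum of the difference of the two Fermi projections was determined in \cite{Pus,PY}, and \cite{BEV} gives the asymptotics of Toeplitz determinants whose symbol is a finite matrix with jumps. We know of no proof of \eqref{MND} for a local potential, nor of the existence of an edge exponent. A local potential has infinite rank, it couples infinitely many channels when $d\ge2$, and its scattering matrices at different energies do not commute.

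We prove these statements here. The amplitude for a particle of energy $x$ and a hole of energy $y$, both close to the Fermi level, turns out to be exactly
\begin{equation}\label{struct}
 A(x,y)=x^{F(x)}\left[\frac{\sin\pi F(-y)}{\pi(x+y)}+U(x,y)\right]y^{-F(-y)},
\end{equation}
where $e^{-2\pi iF}$ is the scattering matrix and $U$ is holomorphic near the origin. The form factors are determinants of this kernel. Its Cauchy part is invariant under dilations and produces the exponent. The smooth part disappears under dilation, and since the dilation may be taken complex we obtain the density itself and not only its averages.

Section~\ref{S2} describes the states of the model, and section~\ref{S3} states the results. Formula \eqref{struct} is derived in section~\ref{S4}. The sum over the excited states is carried out in section~\ref{S5}, and the exponents \eqref{MND} are obtained in section~\ref{S6}. Two appendices contain the convergence of the energy distributions and the estimates on Cauchy determinants.

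\section{States of the model}\label{S2}

\subsection{Thermodynamic limit of the initial state}

Let $V$ be real, bounded and zero outside an open ball $B\subset\R^d$. On $L^2(\R^d)$ we set
\[
 h_0=-\Delta-\mu,\qquad h=h_0+V,\qquad P=\mathbf 1(h_0<0),\qquad Q=\mathbf 1(h<0),
\]
and $\cH_-=\Ran Q$, $\cH_+=\Ran Q^\perp$, where $Q^\perp=1-Q$. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms. Scalar products are antilinear on the left, and $\asymp$ means equality up to positive constant factors.

Let $\Lambda_L\supset\overline B$ be bounded open sets increasing to $\R^d$, and let $h_{0,L},h_L$ be the corresponding Dirichlet operators. Let $\Omega_L$ be the Slater determinant of the eigenfunctions of $h_{0,L}$ with negative eigenvalue, and $E_L$ the sum of these eigenvalues. We take $\psi_{\rm in}=\Omega_L$ for photoemission. For absorption, $\psi_{\rm in}$ is the normalized vector $a^*(f)\Omega_L$, with a fixed orbital $0\ne f\in C_c^\infty(B)$. The two cases are treated together through the subspace of occupied states
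\begin{equation}\label{W}
 W=\Ran P\qquad\text{or}\qquad W=\Ran P+\mathbb Cf ,
\end{equation}
whose orthogonal projection is denoted by $\Pi$. A nonzero compactly supported function never belongs to $\Ran P$. The operator $h\Pi$ is bounded. The operator $(1-\Pi)h\Pi$ is Hilbert--Schmidt, because $\mathbf 1_Be^{-h_0}$ is.

\begin{prop}\label{TL}
The measures $\sigma_L$ of \eqref{sum} converge weakly to a probability measure $\sigma$, which does not depend on the sets $\Lambda_L$.
\end{prop}

The proof is in appendix~\ref{AA}.

\subsection{Scattering states and the shift operator}

The space of channels is $\cK=L^2(\mathbb S^{d-1})$, which is $\mathbb C^2$ for $d=1$. With $k=\sqrt{\mu+z}$, put
\[
 (\Gamma(z)w)(\omega)=2^{-1/2}(2\pi)^{-d/2}k^{(d-2)/2}\int e^{-ik\omega\cdot\mathbf x}w(\mathbf x)\,d\mathbf x .
\]
From $L^2(B)$ to $\cK$ this is a Hilbert--Schmidt operator, holomorphic in $z\notin(-\infty,-\mu]$. The map $\cF_0w(x)=\Gamma(x)w$ extends to a unitary onto $L^2((-\mu,\infty);\cK)$ which diagonalizes $h_0$. Let $R(z)=(h-z)^{-1}$. We use the following classical facts \cite{Kato,RS,Yaf}.

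\begin{itemize}
\item The spectrum of $h$ in $(-\mu,\infty)$ is purely absolutely continuous. The operator $\mathbf 1_BR(z)\mathbf 1_B$ continues holomorphically across this interval from either half-plane.
\item The maps $\cF_\pm w(x)=\Gamma(x)(1-VR(x\pm i0))w$, defined for compactly supported $w$, extend to unitaries from the absolutely continuous subspace of $h$ onto $L^2((-\mu,\infty);\cK)$. They vanish on the bound states and turn $h$ into multiplication by $x$.
\item One has $\cF_+w(x)=S(x)\cF_-w(x)$, with the unitary scattering matrix
\[
S(x)=1-2\pi i\,\Gamma(x)\big(V-VR(x+i0)V\big)\Gamma(x)^* .
\]
\end{itemize}

Thus $S-1$ is holomorphic near the real half-line, with values in the trace class. Two further consequences will be needed. First, for $|z|\le\mu/2$,
\begin{equation}\label{Rbound}
 \|\mathbf 1_BR(z)\|^2=\frac{\|\mathbf 1_B\im R(z)\mathbf 1_B\|}{|\im z|}\le\frac C{|\im z|}.
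\end{equation}
Second, for any $w\in L^2(\R^d)$, the vector $\mathbf 1_BR(z)w$ is locally a holomorphic function plus the Cauchy transform of an $L^2$ density of norm at most $C\|w\|$. It therefore has boundary values in $L^2_{\rm loc}(-\mu,\infty)$ which depend continuously on $w$. By density,
\begin{equation}\label{bv}
 \cF_\pm w(x)=\cF_0w(x)-\Gamma(x)VR(x\pm i0)w\qquad\text{for all }w\in L^2(\R^d).
\end{equation}

Our only hypothesis is
\begin{equation}\label{H}
 -1\ \text{ is not an eigenvalue of }S(0).
\end{equation}
The scattering matrix is analytic in the energy and tends to $1$ at high energy, so \eqref{H} excludes only isolated values of $\mu$.

\begin{Def}
The shift operator is $F(z)=\frac i{2\pi}\log S(z)$, with the principal logarithm. We write $F=F(0)$ and fix an orthonormal eigenbasis of $F$, with eigenvalues $F_j=-\delta_j/\pi\in(-\frac12,\frac12)$. We set $\theta=\tr F^2$.
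\end{Def}

The shift operator is holomorphic near $0$ with values in the trace class, and it is self-adjoint for real $z$. Fix any $b$ with $\|F\|<b<\frac12$, and put $\eps=1-2b$. Choose $r_0<\min(1,\mu/2)$ such that $F(z)$ is holomorphic near the disc $|z|\le r_0$ and satisfies $\|F(z)\|<b$ on it. With $z^X=e^{X\log z}$ we then have, in this disc,
\begin{equation}\label{pow}
 \|z^{\pm F(\pm z)}\|\le C|z|^{-b},\qquad \|z^{\pm F(\pm z)}-z^{\pm F}\|\le C|z|^{1-b}.
\end{equation}
Near the Fermi level we use the spectral representation
\begin{equation}\label{hat}
 \hat w(x)=e^{i\pi F(x)}\cF_+w(x)=e^{-i\pi F(x)}\cF_-w(x),\qquad |x|<r_0 .
\end{equation}
A particle is labeled by its energy $x>0$. A hole is labeled by its depth $y>0$, so that its wave function is $\hat w(-y)$.

\section{The main results}\label{S3}

We assume \eqref{H} throughout.

\subsection{Arbitrary potentials}

The initial state may force some levels above the new Fermi sea to be occupied, and some levels inside it to be empty.

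\begin{Def}
The spaces of forced particles and forced holes are $\cN_+=W\cap\cH_+$ and $\cN_-=W^\perp\cap\cH_-$.
\end{Def}

We show in Lemma~\ref{forced} that these spaces are finite-dimensional. We also show that every nonzero $\phi\in\cN_\pm$ has, for small $x>0$, the form
\begin{equation}\label{gphi}
 \hat\phi(\pm x)=x^{\pm F(\pm x)}g_\phi(x),
\end{equation}
where $g_\phi$ is holomorphic near $0$ and does not vanish identically. Filtering by the order of vanishing at $0$, we choose bases $(\phi_a)$ of $\cN_+$ and of $\cN_-$ such that
\[
 g_{\phi_a}(x)=x^{k_a}\big(v_a+O(x)\big),\qquad v_a\in\cK,
\]
and such that the vectors $v_a$ with a given sign and a given level $k_a=k$ are linearly independent. We set
\begin{equation}\label{G}
 \kappa=\dim\cN_+-\dim\cN_-,\qquad m=\sum_a(2k_a+1),\qquad
 \cG(s)=\prod_\pm\prod_{k\ge0}\det\big[\langle v_a,s^{2k+1\pm2F}v_{a'}\rangle\big].
\end{equation}
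The sum runs over both bases. In each determinant, $a$ and $a'$ run over the basis vectors of sign $\pm$ and level $k$, and an empty determinant equals $1$.

Call a finitely supported sequence of integers $\bn=(n_j)$ \emph{admissible} if $\sum_jn_j=\kappa$ and $m-\sum_jn_j^2$ is a nonnegative even integer. Its exponent is
\begin{equation}\label{gamma}
 \gamma_\bn=\sum_j(F_j+n_j)^2+\Big(m-\sum_jn_j^2\Big)=\theta+m+2\sum_jn_jF_j .
\end{equation}
These sequences play the role of the classes of critical states of \cite{KKMST}.

\begin{theorem}\label{T1}
The support of $\sigma$ has a finite minimum $E_0$, and $\sigma$ has a real-analytic density $\rho$ on some interval $(E_0,E_0+r)$. There are summable coefficients $c_\bn\ge0$, indexed by the admissible sequences and not all zero, such that as $s\downarrow0$
\begin{align}
 \sigma\big([E_0,E_0+s]\big)&=\big(1+O(s^\eps)\big)\sum_\bn c_\bn\,s^{\gamma_\bn}\ \asymp\ s^\theta\,\cG(s),\label{T1a}\\
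 \rho(E_0+s)&=\sum_\bn c_\bn\big(\gamma_\bn+O(s^\eps)\big)\,s^{\gamma_\bn-1}.\label{T1b}
\end{align}
The error in \eqref{T1b} is uniform in $\bn$.
\end{theorem}

The exponents $\gamma_\bn$ form a bounded set, so the theorem implies that the edge exponent always exists:
\[
 \lim_{s\downarrow0}\frac{s\,\rho(E_0+s)}{\sigma([E_0,E_0+s])}=\gamma:=\inf\{\gamma_\bn:\ c_\bn>0\}=\theta+\lim_{s\downarrow0}\frac{\log\cG(s)}{\log s}.
\]
If the infimum is attained, as it always is for $d=1$, then $\sigma([E_0,E_0+s])\sim c\,s^\gamma$ with $c>0$. Otherwise $s^\gamma$ is multiplied by a slowly varying function.

\subsection{Potentials below the unitarity limit}

We say that $V$ is \emph{transversal} if $\Ran P\cap\cH_+=\Ran P^\perp\cap\cH_-=\{0\}$.

\begin{theorem}\label{T2}
Let $V$ be transversal.

(i) In photoemission, $\sigma([E_0,E_0+s])=c\,s^\theta(1+O(s^\eps))$ with $c>0$. If $S(0)\ne1$, then
\[
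 \rho(E_0+s)=c\,\theta\,s^{\theta-1}\big(1+O(s^\eps)\big).
\]

(ii) There is a linear map $f\mapsto v(f)\in\cK$ such that, in absorption and whenever $v(f)\ne0$,
\[
 \rho(E_0+s)=\big(1+O(s^\eps)\big)\sum_jc_j\,s^{\theta-2\delta_j/\pi},\qquad c_j\asymp|v_j(f)|^2 .
\]
The component $v_j$ is a nonzero functional on $C_c^\infty(B)$ for every $j$ with $\delta_j\ne0$. In particular, if there is a positive phase shift, then $\rho(E_0+s)\sim c\,s^{\theta-2\delta_{\max}/\pi}$ with $c>0$ for all $f$ outside a proper subspace.
\end{theorem}

These are the laws \eqref{MND}. The next statement shows that they hold well beyond perturbation theory.

\begin{prop}\label{P3}
Suppose that $gV$ satisfies \eqref{H} for every $g\in[0,1]$, that is, no phase shift reaches $\pm\pi/2$ as the potential is switched on. Then $gV$ is transversal for all but finitely many $g\in[0,1]$. If $V\ge0$ or $V\le0$, there is no exception.
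\end{prop}

\begin{rem}
Transversality is also necessary for (i). Indeed, by \eqref{G}, each forced particle or hole raises $\gamma$ by at least $1-2\|F\|$.
\end{rem}

\section{Form factors and the Cauchy kernel}\label{S4}

\subsection{The equation at the Fermi boundary}

We define operators from $\cH_-$ to $\cH_+$ by their kernels in the representation \eqref{hat}. On $(0,r_0)^2$, and with the value zero elsewhere, put
\[
 T(x,y)=x^{F(x)}\frac{\sin\pi F(-y)}{\pi(x+y)}\,y^{-F(-y)},\qquad
 \widetilde T(x,y)=x^{F(x)}\frac{\sin\pi F(x)}{\pi(x+y)}\,y^{-F(-y)} .
\]
Let $C_a$ be the operator whose kernel is the restriction to $(0,a)^2$ of the Cauchy kernel
\begin{equation}\label{C}
 C(x,y)=\frac{\sin\pi F}{\pi}\,\frac{(x/y)^F}{x+y}.
\end{equation}
It is bounded by Lemma~\ref{cauchy}. Replace the three factors of $T$ one at a time and use \eqref{pow}. This gives
\begin{equation}\label{TC}
 \|T(x,y)-C(x,y)\|_2\le C|xy|^{-b},
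\end{equation}
also when $x$ and $y$ lie on a common ray of the right half-plane. The same bound holds for $\widetilde T$. Hence $T$ and $\widetilde T$ are bounded.

A bounded operator $X$ with values in $\cH_\pm$ will be called \emph{regular} if
\[
 \widehat{Xu}(\pm x)=x^{\pm F(\pm x)}g(x)u,\qquad 0<x<r_0/2,
\]
where $g$ is a bounded holomorphic function on $|z|<r_0/2$ whose values are Hilbert--Schmidt operators into $\cK$. Regularity is preserved under right multiplication by bounded operators. If $X$ is regular, then $\mathbf 1(|h|<r_0/2)X$ is Hilbert--Schmidt.

\begin{lemma}\label{RH}
The restriction of $Q^\perp-TQ$ to $W$ is regular. So is the restriction of $Q+\widetilde T^*Q^\perp$ to $\Ran P^\perp$.
\end{lemma}

\begin{proof}
Let $w=w_0+f'$ with $w_0\in\Ran P$ and $f'\in L^2(B)$. On $W$ the map $w\mapsto f'$ is bounded and has rank at most one. Put
\[
 \Phi(z)=\Gamma(z)\big(f'-VR(z)w\big),\qquad z\notin\R .
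\]
By \eqref{bv},
\begin{equation}\label{Phibv}
 \Phi(x\pm i0)=\cF_\pm w(x)-\cF_0w_0(x),\qquad x>-\mu .
\end{equation}
The last term vanishes for $x>0$. So for $0<x,y<r_0$,
\[
 \Phi(x\pm i0)=e^{\mp i\pi F(x)}\hat w(x),\qquad
 \Phi(-y+i0)-\Phi(-y-i0)=-2i\sin\pi F(-y)\,\hat w(-y).
\]
Set $\Theta(z)=(-z)^{-F(z)}\Phi(z)$. Only functions of $F(z)$ at the same point $z$ are multiplied here, so they commute. Both boundary values of $\Theta$ at $x>0$ equal $x^{-F(x)}\hat w(x)$. Its jump at $-y$ is $-2i\sin\pi F(-y)\,y^{-F(-y)}\hat w(-y)$. Since $b<\frac12$, \eqref{pow} shows that the boundary values are attained in $L^1(-r_0,r_0)$. Cauchy's formula in the two half-discs gives
\begin{equation}\label{Theta}
 \Theta(z)=\int_0^{r_0}\frac{\sin\pi F(-y)}{\pi(z+y)}\,y^{-F(-y)}\hat w(-y)\,dy+g_w(z),\qquad
 g_w(z)=\oint_{|\zeta|=r_0}\frac{\Theta(\zeta)}{\zeta-z}\frac{d\zeta}{2\pi i}.
\end{equation}
By \eqref{Rbound}, the map $(w,f')\mapsto\Theta(\zeta)$ has Hilbert--Schmidt norm $O(|\im\zeta|^{-1/2})$ on the circle, which is integrable. So $(w,f')\mapsto g_w(z)$ is Hilbert--Schmidt, holomorphic and bounded for $|z|<r_0/2$. Letting $z\to x+i0$ proves the first claim.

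For $w\in\Ran P^\perp$ take $\Phi(z)=-\Gamma(z)VR(z)w$. Then \eqref{Phibv} holds with $w_0=w$, and its last term vanishes for $x<0$. Now $\Theta(z)=z^{F(z)}\Phi(z)$ equals $y^{F(-y)}\hat w(-y)$ on both sides of the negative axis, and has the jump $-2i\sin\pi F(x)\,x^{F(x)}\hat w(x)$ at $x>0$. Cauchy's formula at $z=-y$ gives the second claim.
\end{proof}

\subsection{Forced particles and holes}

We shall use the following remark several times. Let $X$ be bounded, with $h_1X-Xh_2=Y$ Hilbert--Schmidt, where $h_1\ge\alpha+\alpha'$, $h_2\le\alpha$ and $\alpha'>0$. Then $X$ is Hilbert--Schmidt, since
\begin{equation}\label{Syl}
 X=\int_0^\infty e^{-th_1}Ye^{th_2}\,dt .
\end{equation}
The operators $VP$ and $VQ$ are Hilbert--Schmidt by the heat kernel bound. Hence so are $\mathbf 1(h\ge\alpha')P$ and $P^\perp\mathbf 1(h\le-\alpha')$.

\begin{lemma}\label{forced}
The operator $Q:W\to\cH_-$ is Fredholm, with kernel $\cN_+$ and cokernel $\cN_-$. Every nonzero $\phi\in\cN_\pm$ has the form \eqref{gphi} with $g_\phi\not\equiv0$.
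\end{lemma}

The Fredholm property also follows from \cite{Pus,PY}. We include the short proof.

\begin{proof}
By Lemma~\ref{RH} and the preceding remark, $Q^\perp$ differs on $W$ from $\mathbf 1(h<r_0/2)TQ$ by a compact operator $X$. Thus $\|w\|\le C\|Qw\|+\|Xw\|$ on $W$. It follows that the kernel $\cN_+$ is finite-dimensional and the range is closed. The orthogonal complement of the range is $\cN_-\subset\Ran P^\perp$. On $\cN_-$ both $\mathbf 1(h>-r_0/2)$ and $\mathbf 1(h\le-r_0/2)$ are compact, by the same two facts. So $\cN_-$ is finite-dimensional.

For $\phi\in\cN_\pm$ the integral term in Cauchy's formula vanishes, which gives \eqref{gphi}. Suppose that $g_\phi\equiv0$. Then $\Phi$ vanishes in a half-disc, hence in the upper half-plane, and \eqref{Phibv} gives $\cF_+\phi=\cF_0w_0$. The two sides are supported on opposite sides of $0$, so both vanish. For a particle we conclude that $\phi=0$, because $\cF_+$ is isometric on $\cH_+$. For a hole we have $w_0=\phi$, and $\cF_0$ is unitary.
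\end{proof}

\subsection{Separation of the smooth part}

Fix $0<\eta<\frac12-b$. For an operator $K:\cH_-\to\cH_+$ and a given window $(0,a)$ we put
\[
 \|K\|_*=\|K\|_2+\|x^{-\eta}\mathbf 1_{x<a}K\|_2 .
\]
A kernel supported in a bounded square and satisfying $\|K(x,y)\|_2\le\alpha(xy)^{-b}$ has $\|K\|_*\le C\alpha$.

\begin{prop}\label{factor}
There are $r\in(0,r_0/2)$ and a bounded operator $A:\cH_-\to\cH_+$ with the following properties.
\begin{itemize}
\item[(i)] $W=\{u+Au:\ u\in\cH_-,\ u\perp\cN_-\}+\cN_+$.
\item[(ii)] $hA$ is bounded and $hA-Ah$ is Hilbert--Schmidt.
\item[(iii)] On $(0,r)^2$ the kernel of $A$ is \eqref{struct}, where $U$ is bounded and holomorphic for $|x|,|y|<r$, with values in the Hilbert--Schmidt operators on $\cK$.
\item[(iv)] $\|A-C_r\|_*<\infty$, for the window $(0,r)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $p_\pm$ be the orthogonal projections onto $\cN_\pm$. They are regular, by Lemma~\ref{forced}. By the same lemma, $W\ominus\cN_+$ is the graph of a bounded operator $A_1$ over $\cH_-\ominus\cN_-$. We extend $A_1$ by zero, so that $p_+A_1=A_1p_-=0$.

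Since $h$ is bounded on $W$ and on $\cH_-$, the operator $hA_1$ is bounded. For $u\perp\cN_-$ and $w=u+A_1u$ we have
\[
 (hA_1-A_1h)u=(Q^\perp-A_1Q)hw .
\]
The operator $Q^\perp-A_1Q$ has finite rank on $W$, and $(1-\Pi)h\Pi$ is Hilbert--Schmidt. So $A_1$ satisfies (i) and (ii). Now define
\[
 D=(1-p_+)(A_1-T)(1-p_-),\qquad A=T+D=A_1+p_+T+Tp_--p_+Tp_- .
\]
The last expression shows that $A$ also satisfies (i) and (ii).

Lemma~\ref{RH}, applied to $u+A_1u\in W$, shows that $(A_1-T)(1-p_-)$ is regular. Hence $D$ is regular. For $u'\in\cH_+\ominus\cN_+$ we have $u'-A_1^*u'\in W^\perp\subset\Ran P^\perp$, so $(A_1-\widetilde T)^*(1-p_+)$ is regular too. The function $[\sin\pi F(x)-\sin\pi F(-y)]/(x+y)$ is holomorphic, so $(\widetilde T-T)^*$ is regular. Hence $D^*$ is regular.

To pass to joint analyticity we use Bernstein's argument \cite{Ber}. Put $I=[r,2r]$ and
\[
 U(x,y)=x^{-F(x)}D(x,y)\,y^{F(-y)},\qquad x,y\in I .
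\]
In each variable, $U$ extends to a bounded holomorphic function on the disc of radius $r_0/2$, with values in the Hilbert--Schmidt valued $L^2$ functions of the other variable. Take $r=r_0/1000$. Then the Bernstein ellipse of $I$ with parameter $400$ lies in this disc. The coefficients of $U$ in the products of normalized Legendre polynomials of $I$ therefore satisfy
\[
 \|U_{ll'}\|_2\le C\min(400^{-l},400^{-l'})\le C\,20^{-l-l'}.
\]
The double series converges uniformly on the product of the ellipses with parameter $19$, which contain the disc of radius $3r$ about $0$. The identity $D(x,y)=x^{F(x)}U(x,y)y^{-F(-y)}$ extends from $I^2$ to $(0,3r)\times I$ by analyticity in $x$, and then to $(0,3r)^2$ by analyticity in $y$. This proves (iii).

Finally, $\mathbf 1_{x\ge r}A$ is Hilbert--Schmidt by (ii) and \eqref{Syl}. For $x<r$, we have $A-C_r=(T-C_r)+D$. The kernel of $T-C_r$ is $O((xy)^{-b})$ by \eqref{TC} and \eqref{pow}, and $D$ is regular. This proves (iv).
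\end{proof}

\section{The sum over the critical states}\label{S5}

\subsection{Representation of the spectrum}

Consider the fermionic Fock space whose vacuum $|0\rangle$ is the filled sea $\cH_-$. The operator $a^*(\phi)$ creates a particle $\phi\in\cH_+$, and $a(\chi)$ creates a hole $\chi\in\cH_-$. The excitation energy $\E$ is the second quantization of $|h|$. For a Hilbert--Schmidt operator $X:\cH_-\to\cH_+$ and finite families $\phi$ and $\chi$, put
\[
 \Psi(X)=\exp\Big(\sum_ia^*(Xu_i)a(u_i)\Big)|0\rangle,\qquad
 \Psi(X;\phi,\chi)=\prod_aa^*(\phi_a)\prod_{a'}a(\chi_{a'})\,\Psi(X),
\]
where $(u_i)$ is an orthonormal basis of $\cH_-$. The components of $\Psi(X)$ are the determinants $\det[X(x_i,y_j)]$. It is standard \cite{PS} that $\Psi(X)$ is the Slater vector of the graph of $X$, and that
\begin{equation}\label{scal}
 \langle\Psi(X),\Psi(X')\rangle=\det(1+X^*X').
\end{equation}

Let $\Pi_X$ be the projection onto this graph. Creating the holes intersects the graph with their orthogonal complement, and multiplies the squared norm by $\det\langle\chi_a,\Pi_X\chi_{a'}\rangle$. Creating the particles then multiplies it by $\det\langle\phi_a,(1-\Pi')\phi_{a'}\rangle$, where $\Pi'\le\Pi_X$ projects onto the intersection. We have $Q\Pi_XQ=(1+X^*X)^{-1}$ and $Q^\perp(1-\Pi_X)Q^\perp=(1+XX^*)^{-1}$. Therefore
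\begin{equation}\label{wick}
 (1+\|X\|^2)^{-n}\Gr(\phi)\Gr(\chi)\le\frac{\|\Psi(X;\phi,\chi)\|^2}{\|\Psi(X)\|^2}\le\Gr(\phi)\Gr(\chi),
\end{equation}
where $\Gr$ is the Gram determinant and $n$ is the total number of vectors.

If $J$ is a spectral projection of $h$, we call $\Psi(JXJ;J\phi,J\chi)$ the \emph{restriction} to $J$. It is the component in which all particles and holes lie in the range of $J$.

The operator $A$ need not be Hilbert--Schmidt; this is the orthogonality catastrophe. We thus introduce $J_M=\mathbf 1(|h|>1/M)$ and write $X^M=J_MXJ_M$. The parameter $M$ replaces the system size of \cite{KKMST}. By Proposition~\ref{factor}(ii) and \eqref{Syl}, $A^M$ is Hilbert--Schmidt. With $\phi$ and $\chi$ the bases of $\cN_+$ and $\cN_-$ chosen in section~\ref{S3}, put
\[
 \Psi_M=\Psi(A^M;J_M\phi,J_M\chi),\qquad Z_M=\|\Psi(C_1^M)\|^2 .
\]
Let $\nu_M$ be the distribution of $\E$ in the normalized vector $\Psi_M$. A measure is called \emph{centered} when it has been translated to have mean zero.

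\begin{prop}\label{cut}
(i) The centered $\nu_M$ have bounded variances and converge weakly to the centered $\sigma$.

(ii) There is $c_*\in(0,\infty)$ such that $\|\Psi_{M/s}\|^2/Z_M\to c_*s^{-\theta}$ for every $s>0$.
\end{prop}

\begin{proof}
Part (i) is proved in appendix~\ref{AA}. For (ii), note that $\|\Psi(C_r^M)\|^2=Z_{rM}$ by dilation. By Proposition~\ref{factor}(iv) and Lemma~\ref{pert}, $\|\Psi(A^M)\|^2/Z_{rM}$ has a positive limit. By Wick's theorem, $\|\Psi_M\|^2/\|\Psi(A^M)\|^2$ is a polynomial in matrix elements of the projection onto the graph of $A^M$. This projection converges strongly, so the ratio converges. Its limit is positive by \eqref{wick}. We conclude with Lemma~\ref{cauchy}.
\end{proof}

\subsection{The Cauchy part}

We now work on the window $1/M<x,y<1$, and put $\PP=\mathbf 1(\E\le1)$. Keep the signs and levels of the bases of $\cN_\pm$, but let $v=(v_a)$ be any family in $\cK$. Define $\Xi_M(v)$ as the vector $\Psi(C_1;\cdot,\cdot)$ with the particles $x^{k_a+F}v_a$ and the holes $y^{k_a-F}v_a$, restricted to the window. Let $\Gr(v)$ be the product, over the signs and levels, of the Gram determinants of the corresponding $v_a$.

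\begin{lemma}\label{model}
There are $c,C>0$ such that, for all large $M$ and all $v$,
\[
 c\,Z_M\Gr(v)\le\|\PP\,\Xi_M(v)\|^2\le\|\Xi_M(v)\|^2\le C\,Z_M\Gr(v).
\]
\end{lemma}

\begin{proof}
By antisymmetry we may assume that the $v_a$ of each sign and level are orthonormal. In channel $j$, a linear combination of the wave functions is $x^{\pm F_j}$ times a polynomial of bounded degree, and $|F_j|<b$. Their Gram matrices are therefore bounded above and below, uniformly in $v$ and in $M\ge2$. By \eqref{wick}, $\|\Xi_M(v)\|^2\asymp Z_M\Gr(v)$.

The operator $e^{\E/2}$ multiplies the kernel by $e^{(x+y)/2}$ and the wave functions by bounded factors. The kernel $(e^{(x+y)/2}-1)C(x,y)$ is $O((xy)^{-b})$. So Lemma~\ref{pert} gives $\|e^{\E/2}\Xi_M(v)\|^2\le CZ_M\Gr(v)$. By Markov's inequality, there is $E_*\ge1$, independent of $v$ and $M$, such that the states with $\E\le E_*$ carry half of $\|\Xi_M(v)\|^2$.

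Restrict $\Xi_M(v)$ to $x,y<1/E_*$. This can only decrease $\|\PP\,\Xi_M(v)\|$. After a dilation by $E_*$, the restricted vector is $\Xi_{M/E_*}(v')$ with $\Gr(v')\asymp\Gr(v)$, and $\PP$ becomes $\mathbf 1(\E\le E_*)$. Since $Z_{M/E_*}\asymp Z_M$, the lower bound follows.
\end{proof}

Return to the actual vectors $v_a$. For $s$ in the half-disc
\[
 \mathcal D=\{s:\ |s|<r,\ \operatorname{Re}s>0\}
\]
put $v_a(s)=s^{k_a+1/2+F}v_a$ for the particles, and $v_a(s)=\bar s^{\,k_a+1/2-F}v_a$ for the holes. Then $\Gr(v(s))=\cG(|s|)$. Since $a(\cdot)$ is antilinear, $\Xi_M(v(s))$ is holomorphic in $s$.

The \emph{charge} of channel $j$ is its number of particles minus its number of holes. The charges commute with $\E$. They all vanish on $\Psi(C_1^M)$, because $C$ is diagonal in the channels. Expanding the $v_a$ in the eigenbasis of $F$, we obtain the orthogonal decomposition
\begin{equation}\label{charges}
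 \Xi_M(v(s))=\sum_\bn s^{\,m/2+\sum_jn_jF_j}\;\Xi_{M,\bn},
\end{equation}
where $\Xi_{M,\bn}$ has charges $\bn$ and does not depend on $s$.

Only admissible sequences occur in \eqref{charges}. Indeed, suppose that a channel receives $p$ of the forced particles and $q$ of the forced holes. By the Pauli principle the levels of the particles are distinct, and so are those of the holes. The channel thus contributes to $m$ an integer which is at least $p^2+q^2\ge(p-q)^2$ and has the parity of $p-q$.

Put $w_{M,\bn}=\|\PP\,\Xi_{M,\bn}\|^2/Z_M$. By \eqref{charges} and \eqref{gamma},
\begin{equation}\label{N0}
 N^0_M(s):=\frac{\langle\Xi_M(v(\bar s)),\PP\,\Xi_M(v(s))\rangle}{Z_M}=\sum_\bn w_{M,\bn}\,s^{\gamma_\bn-\theta},
 \qquad N_M^0(|s|)\asymp\cG(|s|),
\end{equation}
the last estimate being Lemma~\ref{model}.

The weights $w_{M,\bn}$ are uniformly summable in $M$. To see this, delete from the $v_a$ their components $j>j_0$. The resulting vector involves finitely many $\bn$. It differs from $\Xi_M(v)$ by $o(\sqrt{Z_M})$ as $j_0\to\infty$, uniformly in $M$, since $\|a^*(\phi)\|=\|a(\phi)\|=\|\phi\|$. So along a subsequence of $M$ the weights converge in $\ell^1$ to some $w_\bn\ge0$, and $N_M^0$ converges on $\mathcal D$ to
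\[
 N^0(s)=\sum_\bn w_\bn s^{\gamma_\bn-\theta},\qquad N^0(|s|)\asymp\cG(|s|).
\]

\subsection{The smooth part}

Formulas \eqref{struct} and \eqref{gphi} allow a complex dilation, in the spirit of \cite{AC}. For $s\in\mathcal D$, let $\Psi_M(s)$ be the vector built on the window $1/M<x,y<1$ from the kernel $sA(sx,sy)$, the particles $s^{1/2}\hat\phi_a(sx)$ and the holes $\bar s^{1/2}\hat\chi_a(-\bar sy)$. It is holomorphic in $s$, and so is
\[
 N_M(s)=\frac{\langle\Psi_M(\bar s),\PP\,\Psi_M(s)\rangle}{Z_M}.
\]
A state of total energy at most $s$ only contains particles and holes of energy at most $s$. For real $s\in(0,r)$, the vector $\Psi_M(s)$ is the dilation of the restriction of $\Psi_{M/s}$ to these energies. Hence
\begin{equation}\label{key}
 N_M(s)=\frac{\|\Psi_{M/s}\|^2}{Z_M}\;\nu_{M/s}([0,s]),\qquad 0<s<r .
\end{equation}

\begin{lemma}\label{smooth}
Uniformly in $s\in\mathcal D$ and in large $M$, one has $|N_M(s)-N_M^0(s)|\le C|s|^\eps\,\cG(|s|)$.
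\end{lemma}

\begin{proof}
The Cauchy kernel satisfies $sC(sx,sy)=C(x,y)$. By \eqref{struct}, \eqref{pow} and \eqref{TC},
\[
 \|sA(sx,sy)-C(x,y)\|_2\le C|s|^{1-2b}(xy)^{-b},\qquad 0<x,y<1 .
\]
By Lemma~\ref{pert}, the vectors $\Psi(\cdot)$ built from these two kernels differ by at most $C|s|^\eps\sqrt{Z_M}$.

Let $\phi$ be a linear combination of the basis particles of level $k$, and let $v_\phi$ be the same combination of the $v_a$. By their linear independence and \eqref{pow}, we have in $L^2((0,1);\cK)$
\[
 \big\|s^{1/2}\hat\phi(sx)-x^{k+F}s^{k+1/2+F}v_\phi\big\|\le C|s|^{k+3/2-b}\|v_\phi\|\le C|s|^\eps\,\|s^{k+1/2+F}v_\phi\| .
\]
The same estimate holds for the holes. Change the basis within each sign and level so that the vectors $v_a(s)$ become orthonormal. This multiplies both $\Psi_M(s)$ and $\Xi_M(v(s))$ by the same scalar, of modulus $\cG(|s|)^{-1/2}$. In the new basis the wave functions have bounded norms, and the true ones differ from the model ones by $O(|s|^\eps)$. Replacing them one at a time gives
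\[
 \|\Psi_M(s)-\Xi_M(v(s))\|\le C|s|^\eps\sqrt{Z_M\,\cG(|s|)}.
\]
The claim follows from the upper bound in Lemma~\ref{model}.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}}

By \eqref{N0} and Lemma~\ref{smooth}, $N_M(s)\ge c\,\cG(s)$ for small real $s$ and large $M$. By \eqref{key} and Proposition~\ref{cut}(ii), it follows that
\[
 \liminf_{M\to\infty}\nu_M([0,s])>0\qquad\text{for every }s>0 .
\]
The variances of the $\nu_M$ are bounded, so their means are bounded as well. By Proposition~\ref{cut}(i), every limit point of $\nu_M$ is a translate of $\sigma$. It is carried by $[0,\infty)$ and gives positive mass to every interval $[0,s]$. This determines the translation. Thus $E_0$ is finite, and $\nu_M$ converges weakly to $\sigma(E_0+\cdot)$.

At every continuity point $s\in(0,r)$, \eqref{key} now gives
\[
 N_M(s)\longrightarrow c_*\,s^{-\theta}\,\sigma([E_0,E_0+s]).
\]
The functions $N_M$ are locally bounded on $\mathcal D$, uniformly in $M$. By Vitali's theorem they converge to a holomorphic function $N$. By right continuity,
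\[
 \sigma([E_0,E_0+s])=c_*^{-1}s^\theta N(s)\qquad\text{for all }0<s<r .
\]
This proves that the density exists and is analytic. Lemma~\ref{smooth} gives $|N(s)-N^0(s)|\le C|s|^\eps N^0(|s|)$ on $\mathcal D$, which is \eqref{T1a} with $c_\bn=w_\bn/c_*$. Since the $\gamma_\bn$ are bounded, $N^0(|s'|)\asymp N^0(s)$ for $|s'-s|\le s/2$. Cauchy's estimate on this disc gives $(N-N^0)'(s)=O(s^{\eps-1}N^0(s))$, which is \eqref{T1b}. \qed

\section{The exponents of Mahan, Nozi\`eres and De Dominicis}\label{S6}

\subsection{Proof of Theorem~\ref{T2}}

In photoemission, transversality means that $\cN_\pm=0$. Then $m=0$, the only admissible sequence is $\bn=0$, and (i) follows from Theorem~\ref{T1}.

For (ii), let $A$ be the operator of Proposition~\ref{factor} for $W=\Ran P$, so that $\Ran P$ is its graph. For $f\in L^2(B)$ put
\[
 \phi_f=(Q^\perp-AQ)f\ \in\ (f+\Ran P)\cap\cH_+ .
\]
By \eqref{Theta}, $\hat\phi_f(x)=x^{F(x)}g_f(x)$, and $v(f):=g_f(0)$ is linear and bounded on $L^2(B)$.

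For the absorption subspace $\Ran P+\mathbb Cf$ we have $\cN_-=0$ and $\cN_+=\mathbb C\phi_f$. If $v(f)\ne0$, the level of $\phi_f$ is $0$. Then $m=\kappa=1$, and the admissible sequences are the unit vectors. Their exponents are $\theta+1-2\delta_j/\pi\ge\frac14$. The component of charge $1$ in channel $j$ is $v_j(f)$ times the vector $\Xi_M$ built from the $j$-th eigenvector of $F$. By Lemma~\ref{model}, its weight is $\asymp|v_j(f)|^2$. Formula \eqref{T1b} gives the stated asymptotics.

Suppose now that $v_j$ vanishes on $C_c^\infty(B)$, hence on $L^2(B)$. Let $u\in\cH_-$ have its spectral support in $(-r,0)$, and put $w=u+Au$. The vector $h_0w$ belongs to $\Ran P$, which is annihilated by $Q^\perp-AQ$. So
\[
 \phi_{Vw}=(Q^\perp-AQ)hw=(hA-Ah)u .
\]
The kernel of $hA-Ah$ is $(x+y)A(x,y)$, and \eqref{struct} gives
\[
 v(Vw)=\int_0^r\Big[\frac{\sin\pi F(-y)}\pi+y\,U(0,y)\Big]y^{-F(-y)}\hat u(-y)\,dy .
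\]
As $u$ is arbitrary, row $j$ of the bracket vanishes for all $y$. Letting $y\to0$ gives $\sin\pi F_j=0$, that is, $\delta_j=0$. \qed

\subsection{Proof of Proposition~\ref{P3}}

Let $Q_g$ and $R_g$ be the Fermi projection and the resolvent of $h_g=h_0+gV$. We first show that $Q_g$ is real-analytic in $g$ in operator norm. We have the principal value formula $Q_g=\frac12-\frac1{2\pi}\int R_g(i\omega)\,d\omega$. For small $t$ it gives, in the weak sense,
\begin{equation}\label{Qg}
 Q_{g+t}-Q_g=\frac1{2\pi}\int_\R R_g(i\omega)\,tV\big(1+t\,\mathbf 1_BR_g(i\omega)V\big)^{-1}\mathbf 1_BR_g(i\omega)\,d\omega .
\end{equation}
The operator $\mathbf 1_BR_g(i\omega)\mathbf 1_B$ is bounded uniformly in $\omega$. Moreover, by Plancherel's theorem,
\[
 \int_\R\|\mathbf 1_BR_g(i\omega)w\|^2d\omega
 =2\pi\int_0^\infty\Big(\|\mathbf 1_Be^{-\tau|h_g|}Q_gw\|^2+\|\mathbf 1_Be^{-\tau|h_g|}Q_g^\perp w\|^2\Big)d\tau\le C\|w\|^2 .
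\]
The inequality is clear for the part of $w$ away from the Fermi level. The remaining part is the Laplace transform of an $L^2$ density, and the Laplace transform is bounded on $L^2(\R_+)$. So the Neumann series in \eqref{Qg} converges in norm.

By Lemma~\ref{forced}, $(P,Q_g)$ is a Fredholm pair for each $g\in[0,1]$. Equivalently \cite{ASS}, $1-(P-Q_g)^2=(P+Q_g-1)^2$ is a Fredholm operator. The kernel of $P+Q_g-1$ is $\cN_+\oplus\cN_-$, and this operator is invertible at $g=0$. By the analytic Fredholm theorem, it is invertible for all but finitely many $g\in[0,1]$.

By norm continuity, the index $\dim\cN_+-\dim\cN_-$ is constant in $g$, hence zero. If $V\le0$, a nonzero $\phi\in\cN_+$ would satisfy
\[
 0\le\langle\phi,h_g\phi\rangle\le\langle\phi,h_0\phi\rangle<0 .
\]
So $\cN_+=0$, and then $\cN_-=0$. If $V\ge0$, the same argument applies with the two spaces exchanged. \qed

\section*{Conclusion}

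We have determined the singularity of the X-ray spectra at their lowest threshold, for all bounded compactly supported potentials satisfying \eqref{H}, in every dimension. As in the XXZ chain, the exponent comes from a Cauchy determinant. The rest of the form factor only fixes the amplitudes and selects the integers added to the shift operator.

Three questions are not settled here. When $S(0)$ has the eigenvalue $-1$, the Cauchy operator \eqref{C} is unbounded and our estimates fail. Beyond the range of Proposition~\ref{P3}, the exponent is given by \eqref{G} in terms of the forced excitations, and we do not give a rule that computes these from the phase shifts alone. Finally, the long-time behavior of the Fourier transform of $\sigma$ also depends on the higher thresholds, due to the bound states and to the bottom of the band, which we have not studied.

\appendix

\section{Convergence of the energy distributions}\label{AA}

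\begin{lemma}\label{conv}
Let $h_n$ be self-adjoint operators, uniformly bounded below, acting in closed subspaces of $L^2(\R^d)$, and extend $e^{-\tau h_n}$ by zero. Let $\Pi_n$ project onto the subspace of a Slater vector of finite energy. This vector either has finitely many particles or belongs to the Fock space of section~\ref{S5}. Suppose that $\|h_n\Pi_n\|$ is bounded, that $e^{-\tau h_n}\to e^{-\tau h}$ and $\Pi_n\to\Pi$ strongly, and that
\[
 Y_n=(1-\Pi_n)h_n\Pi_n\longrightarrow(1-\Pi)h\Pi
\]
in Hilbert--Schmidt norm. Then the centered energy distributions $\sigma_n^0$ of these vectors have bounded variances. They converge weakly to a centered probability measure which depends only on $h$ and $\Pi$.
\end{lemma}

\begin{proof}
The variance of $\sigma_n^0$ is $\|Y_n\|_2^2$. The second derivative $\mathcal V_n(\tau)$ of $\log\int e^{-\tau E}d\sigma_n^0(E)$ is the variance of the energy in the Slater vector of $e^{-\tau h_n/2}\Ran\Pi_n$. Put
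\[
 G_n=\Pi_ne^{-\tau h_n}\Pi_n+1-\Pi_n,\qquad O_n=e^{-\tau h_n/2}\Pi_nG_n^{-1/2}.
\]
By Jensen's inequality, $G_n\ge e^{-C\tau}$. The operator $O_n$ is a partial isometry onto the evolved subspace, so
\[
 \mathcal V_n(\tau)=\|(1-O_nO_n^*)h_nO_n\|_2^2=\|(1-O_nO_n^*)e^{-\tau h_n/2}\,Y_n\,G_n^{-1/2}\|_2^2 .
\]
The factors surrounding $Y_n$ are self-adjoint and converge strongly. Hence $\mathcal V_n$ is locally bounded and converges pointwise to a function determined by $h$ and $\Pi$. Consequently
\[
 \int e^{-\tau E}d\sigma_n^0(E)=\exp\int_0^\tau(\tau-t)\,\mathcal V_n(t)\,dt
\]
converges for every $\tau\ge0$. The $\sigma_n^0$ are tight. The bound at $2\tau$ gives uniform integrability, so every limit point has the limiting Laplace transform, which determines it.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{TL}]
Put $P_L=\mathbf 1(h_{0,L}<0)$. The Dirichlet heat kernels increase to those of $\R^d$. So the semigroups converge strongly, and $\mathbf 1_Be^{-h_{0,L}}$ converges in Hilbert--Schmidt norm. As $0$ is not an eigenvalue of $h_0$, the operators $P_L$, $h_{0,L}P_L$ and $e^{h_{0,L}}P_L$ converge strongly. Hence $\mathbf 1_BP_L\to\mathbf 1_BP$ in Hilbert--Schmidt norm.

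In photoemission, $Y_L=(1-P_L)VP_L$, and the mean of $\sigma_L$ is $\tr P_LVP_L$. Both converge. In absorption, let $f_L$ be the normalized vector $(1-P_L)f$. Both $f_L$ and $h_Lf_L$ converge. Now $Y_L=(1-\Pi_L)(VP_L+|h_Lf_L\rangle\langle f_L|)$, and the mean contains the additional term $\langle f_L,h_Lf_L\rangle$. These converge as well. Lemma~\ref{conv} applies in both cases.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cut}(i)]
Let $\pi_M$ and $\pi_\infty$ be the projections of $\cH_-$ onto the orthogonal complements of $J_M\cN_-$ and of $\cN_-$. Since $J_M\to1$ strongly, $\pi_M-\pi_\infty$ has bounded rank and tends to zero in norm. The subspace of $\Psi_M$ is the range of
\[
 X_M(u,\phi)=(1+A^M)\pi_Mu+J_M\phi,\qquad(u,\phi)\in(\cH_-\ominus\cN_-)\oplus\cN_+ .
\]
For large $M$ these operators are uniformly bounded below, and $hX_M$ is uniformly bounded. They converge strongly, together with their adjoints, to an operator with range $W$. So the projections $\Pi_M$ onto their ranges converge strongly to $\Pi$.

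Put $h'(u,\phi)=(\pi_\infty hu,0)$. Then
\[
 (hX_M-X_Mh')(u,\phi)=(hA-Ah)^M\pi_Mu+(1+A^M)(h\pi_M-\pi_M\pi_\infty h)u+J_Mh\phi .
\]
Each term converges in Hilbert--Schmidt norm. The same is then true of
\[
 (1-\Pi_M)h\Pi_M=(1-\Pi_M)(hX_M-X_Mh')(X_M^*X_M)^{-1}X_M^*,
\]
whose limit is $(1-\Pi)h\Pi$. Lemma~\ref{conv} applies, with the same limit as in Proposition~\ref{TL}.
\end{proof}

\section{Estimates on Cauchy determinants}\label{AB}

In the variable $\log x$, the kernel \eqref{C} becomes the convolution operator $\mathsf c$ whose kernel and symbol in channel $j$ are
\begin{equation}\label{symbol}
 \mathsf c_j(u)=\frac{\sin\pi F_j}{2\pi}\,\frac{e^{F_ju}}{\cosh(u/2)},\qquad
 \hat{\mathsf c}_j(\xi)=\frac{\sin\pi F_j}{\cos\pi(F_j-i\xi)} .
\end{equation}
In particular, $\|\mathsf c(u)\|_2\le Ce^{-(1/2-b)|u|}$. It follows that $x^\eta C_a$ is Hilbert--Schmidt.

\begin{lemma}\label{pert}
Let $\|K\|_*<\infty$, for the window $(0,a)$. Then the ratio $\|\Psi((C_a+K)^M)\|/\|\Psi(C_a^M)\|$ has a finite positive limit as $M\to\infty$. For $\|K\|_*$ in a bounded set, and uniformly in $M$,
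\[
 \|\Psi((C_a+K)^M)-\Psi(C_a^M)\|\le C\|K\|_*\,\|\Psi(C_a^M)\| .
\]
\end{lemma}

\begin{proof}
By \eqref{scal}, the squared ratio equals $\det\big(1+(1+C_a^{M*}C_a^M)^{-1}X_M\big)$, where
\[
 X_M=C_a^{M*}K^M+K^{M*}C_a^M+K^{M*}K^M .
\]
Write $C_a^{M*}K^M=(x^\eta C_a^M)^*(x^{-\eta}\mathbf 1_{x<a}K^M)$. This shows that $X_M$ converges in trace norm, and that $\|X_M\|_1\le C\|K\|_*+\|K\|_*^2$. The determinant therefore converges to that of
\[
 (1+C_a^*C_a)^{-1}\big(1+(C_a+K)^*(C_a+K)\big),
\]
which is an invertible operator. This proves the first claim.

The determinant is at most $e^{\|X_M\|_1}$. So the entire function $t\mapsto\Psi((C_a+tK)^M)/\|\Psi(C_a^M)\|$ is uniformly bounded when $|t|\,\|K\|_*$ is bounded. The Schwarz lemma gives the second claim.
\end{proof}

\begin{lemma}\label{cauchy}
One has $\|C_a\|\le\tan\pi\|F\|$, and $Z_{aM}/Z_M\to a^\theta$ for every $a>0$.
\end{lemma}

\begin{proof}
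The first claim follows from \eqref{symbol}. For the second we may take $a>1$. By dilation, $Z_{aM}=\|\Psi(C_a^M)\|^2$, and $\|C_a-C_1\|_*<\infty$. So the ratio has a positive limit, by Lemma~\ref{pert}. To identify it, it suffices to prove the Szeg\H o--Kac estimate $\log Z_M=\theta\log M+O(1)$.

Let $\iota$ be the indicator function of an interval of length $\log M$, and put $X=\mathsf c^*\mathsf c$. Then $Z_M=\det(1+\iota\,\mathsf c^*\iota\,\mathsf c\,\iota)$. The kernels of $\mathsf c$ and $X$ decay exponentially, so $\|(1-\iota)\mathsf c\,\iota\|_2$ and $\|(1-\iota)X\iota\|_2$ are bounded in $M$. The first bound gives $\log Z_M=\tr\log(1+\iota X\iota)+O(1)$. By the Schur complement formula,
\[
 0\le\tr\big[\iota(t+X)^{-1}\iota-\iota(t+\iota X\iota)^{-1}\iota\big]\le t^{-3}\|(1-\iota)X\iota\|_2^2 .
\]
Integrating over $t\ge1$, we get $\log Z_M=\tr\big[\iota\log(1+X)\iota\big]+O(1)$. By \eqref{symbol}, this trace is $\log M$ times the sum over $j$ of
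\[
 \frac1{2\pi}\int_\R\log\frac{\cosh^2\pi\xi}{\cosh^2\pi\xi-\sin^2\pi F_j}\,d\xi .
\]
This integral vanishes at $F_j=0$. Its derivative with respect to $F_j$ is
\[
 \int_\R\frac{\sin2\pi F_j}{\cosh2\pi\xi+\cos2\pi F_j}\,d\xi=2F_j ,
\]
so it equals $F_j^2$.
\end{proof}

\end{document}
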